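# The Picard group of the Weyl algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the group of invertible bimodules over the complex Weyl algebra $A_n$ is canonically isomorphic to the group of polynomial symplectomorphisms of $\mathbb C^{2n}$, for every $n$. This was conjectured by Belov-Kanel and Kontsevich. The proof combines sheaf quantization of Hamiltonian isotopies, the Riemann–Hilbert correspondence and reduction modulo $p$.

## 1. Introduction

Let $A=A_n(\mathbb C)$, with generators $\hat x_1,\dots,\hat x_{2n}$. Let $\operatorname{Pic}(A)$ be the group of isomorphism classes of invertible $\mathbb C$-central bimodules. Let $\operatorname{Symp}_n$ be the group of polynomial automorphisms of $\mathbb C^{2n}$ preserving the standard symplectic form $\omega$.

Smith's work on whether $A_1$ can be a fixed ring [Sm] rests on a description of $\operatorname{Pic}(A_1)$. Tikaradze [T] points out that no such description is available in higher dimension, and uses reduction modulo $p$ instead. The two methods are linked, because modulo $p$ an invertible bimodule induces an automorphism of the centre. (This automorphism need not be trivial. That possibility is overlooked in [T, Proposition 1], which fails for $A_n(k)\rtimes\{\pm1\}$ with the dual $\mathbb Z/2$-action. Nothing from [T] is used here.)

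Belov-Kanel and Kontsevich [BK] conjectured that $\operatorname{Aut}(A)\cong\operatorname{Symp}_n$ (Conjecture 1), that the action of an automorphism on the centre is independent of $p$ (Conjecture 3), and that $\operatorname{Pic}(A)\cong\operatorname{Symp}_n$ (Conjecture 6). The following was known.

* For $n=1$ the three groups are isomorphic, by work of Jung, Dixmier and Stafford [St2]. For all $n$, the tame subgroups of $\operatorname{Aut}(A)$ and $\operatorname{Symp}_n$ are isomorphic [BK].
* Kontsevich [K, Conjecture 5] predicted that every smooth closed connected Lagrangian with $H_1=0$ in a cotangent bundle is the support, modulo large primes, of a unique holonomic module of multiplicity one. Dodd [Do] claimed a version of this and deduced Conjecture 6.
* Kanel-Belov and Fedorov [KF] recently disproved both Kontsevich's conjecture and Dodd's existence theorem. One of their counterexamples is the graph of Long's non-invertible symplectic endomorphism of $\mathbb C^4$ [L]. They also proved that a quantization of a graph, if it exists, is unique and projective of rank one.
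* A proof of Conjecture 1 was outlined in the preprint [KEY]. To my knowledge it has not been confirmed, and I do not use it.

Over a finite field $k$ of characteristic $p$, there is a ring isomorphism
$$\iota:k[x_1,\dots,x_{2n}]\to Z(A_n(k)),\qquad \sum c_\alpha x^\alpha\mapsto\sum c_\alpha^p\,\hat x^{p\alpha}.$$
All our objects have models over a finitely generated subring $R\subset\mathbb C$. A statement holds *for almost all $k$* if, after enlarging $R$, it holds for the reductions at all closed points of $\operatorname{Spec}R$, where $k$ denotes the residue field. An invertible bimodule $K$ *quantizes* $\varphi\in\operatorname{Symp}_n$ if, for almost all $k$,
$$\iota(f)\,m=m\,\iota(f\circ\varphi)\qquad(f\in k[x],\ m\in K_k).\tag{1}$$

**Theorem.** *Every $\varphi\in\operatorname{Symp}_n$ is quantized by an invertible bimodule $K_\varphi$, unique up to isomorphism. The map $\varphi\mapsto K_\varphi$ is a group isomorphism*
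$$\operatorname{Symp}_n\xrightarrow{\ \sim\ }\operatorname{Pic}(A_n(\mathbb C)).$$

**Corollary A.** *For every $r\ge2$, the outer automorphism group of the $\mathbb C$-algebra $\operatorname{Mat}_r(A)$ is isomorphic to $\operatorname{Symp}_n$.*

**Corollary B** (Conjecture 3 of [BK]). *For $\Phi\in\operatorname{Aut}(A)$ there is a unique $\varphi\in\operatorname{Symp}_n$ with $\Phi_k(\iota f)=\iota(f\circ\varphi)$ for almost all $k$. The map $\Phi\mapsto\varphi^{-1}$ is an injective homomorphism. If $\Phi$ is defined over a ring $R\subset\mathbb C$ smooth over $\mathbb Z$, then $\varphi$ is defined over $R\otimes\mathbb Q$.*

**Corollary C.** *Let $L\subset T^*\mathbb C^n$ be the image of the zero section under a polynomial symplectomorphism. There is a unique holonomic module whose reduction has support $L$, with multiplicity one, for almost all $k$. In particular, the Lagrangian affine spaces of [KF] cannot be made linear by a polynomial symplectomorphism.*

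I do not prove that $K_\varphi$ is free as a left module. By the theorem, that is exactly what remains of the canonical form of Conjecture 1.

The main task is to construct $K_\varphi$. Since $\varphi$ is invertible, its graph is moved to a linear Lagrangian by a Hamiltonian isotopy of the ambient space. In §4 we use this isotopy to construct a regular holonomic module in one extra variable. In §5 we compute the support of that module modulo $p$.

The extra variable comes from Tamarkin [Ta], and the cut-off in §4 is a variant of the microlocal cut-off lemma of [KS]. The use of centres modulo $p$ goes back to Tsuchimoto [Ts] and [BK]. Controlling an $\hbar$-deformation by conditions at infinity is an idea of [Do].

## 2. Reduction modulo $p$

We use generic freeness [MR, §9.4] throughout. Finitely generated modules, and their associated graded modules for good filtrations, may be assumed free over $R$. Hence exact sequences, Hilbert functions, and the supports and multiplicities of associated graded modules are preserved for almost all $k$. We often omit the subscript $k$ on varieties and polynomials.

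Let $Y$ be smooth and affine of dimension $m$ over $k$. The ring $D(Y)$ of crystalline differential operators is an Azumaya algebra of degree $p^m$ [BMR]. Its centre is the isomorphic image of $\mathcal O(T^*Y)$ under
$$\iota(f)=f^p,\qquad \iota(\vartheta)=\vartheta^p-\vartheta^{[p]},$$
for functions $f$ and vector fields $\vartheta$. Thus a finitely generated module $M$ has a support $\operatorname{Supp}M\subset T^*Y$. Its generic length along a component is a multiple of $p^m$, and *multiplicity one* means length $p^m$. Supports commute with étale pullback. For Weyl algebras and $p>2$, they also commute with linear symplectic changes of variables [BK].

**Lemma 1.** *Let $(D,D_0)$ be either $(D(Y),\mathcal O(Y))$, with $Y$ a smooth affine complex variety, or $A\otimes A^{\rm op}$ together with one of its two factors. Let $M$ be a finitely generated $D$-module. If $M_k$ is finitely generated over $D_{0,k}$ for almost all $k$, then $M$ is finitely generated over $D_0$.*

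*Proof.* Filter $D$ by order in the first case, and by degree in the other factor in the second. Choose a good filtration with $\operatorname{gr}M_R$ free over $R$. Its graded pieces are projective $R$-modules, and their reductions are the graded pieces of $M_k$. They vanish in large degrees at one closed point, so they vanish in large degrees over $R$. ∎

**Lemma 2.** *Let $L$ be an invertible $A$-bimodule. Suppose the left and right actions of the centre on $L_k$ agree for a Zariski dense set of closed points of $\operatorname{Spec}R$. Then $L\cong A$.*

*Proof.* The hypothesis persists when $R$ is enlarged. At the given points, $L_k$ is the tensor product of the Azumaya algebra $A_k$ with a line bundle on affine space. So $L_k\cong A_k$ as a bimodule.

As a left module, $L$ is projective. It has rank one because its endomorphism ring is a domain. Identify it with a left ideal $I\subset A$, and use the filtration by total degree. For almost all $k$, the ideals $I$ and $I_k$ have the same Hilbert function. For some such $k$, the ideal $I_k$ is principal, with a generator of degree $j$. Hence $I$ contains an element $a$ of degree $j$, and comparison of Hilbert functions gives $I=Aa$.

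The right action is therefore given by $a\cdot f=\sigma(f)a$ for an endomorphism $\sigma$ of $A$. At a dense set of points $\sigma_k$ is inner. The units of $A_k$ are scalars, so $\sigma_k=\mathrm{id}$ at these points. Hence $\sigma=\mathrm{id}$. ∎

Regularity of an algebraic $D$-module always includes regularity at infinity.

**Lemma 3.** *Let $Y$ be a smooth affine complex variety. Let $t,v\in\mathcal O(Y)$ define smooth, transverse, possibly empty divisors. Let $\mathcal M$ be a regular holonomic module on $\{t\ne0\}$ whose characteristic variety lies in the union of the zero section and the conormal bundle of $\{v=0\}$. Let $\vartheta$ be a logarithmic vector field on $Y$, that is, one tangent to both divisors. Then, for almost all $k$, the symbol of $\vartheta$ restricted to $\operatorname{Supp}\mathcal M_k$ is integral over $\mathcal O(Y_k)$.*

*Proof.* It suffices to treat $\mathcal M[1/v]$ and the $v$-torsion submodule of $\mathcal M$ separately. The first is a regular connection on $\{tv\ne0\}$. By Kashiwara's equivalence, the second is the direct image of a regular connection on $\{v=0,\ t\neq0\}$.

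By Deligne's logarithmic extension theorem [De], each is generated by a finitely generated $\mathcal O(Y)$-submodule stable under all logarithmic vector fields. In the first case take a sufficiently high twist of a logarithmic extension. In the second take a logarithmic extension of $\ker v$.

Modulo $p$, the field $\vartheta^{[p]}$ is again logarithmic, so $\iota(\vartheta)$ preserves the image of this submodule. On that image it satisfies a monic equation over $\iota(\mathcal O(Y_k))$. The equation is central, so it holds on the whole module. ∎

## 3. A polarization that separates the sheets

Fix $\varphi\in\operatorname{Symp}_n$ and put $N=2n$. The algebra $A\otimes A^{\rm op}$ is the Weyl algebra of $V=\mathbb C^N\times\mathbb C^N$, with points $(y,x)$ and form $\omega_V=\omega\oplus(-\omega)$. Let $\gamma(x)=(\varphi(x),x)$. Its image $\Gamma$ is Lagrangian, and $\mathcal O(\Gamma)=\mathbb C[x]$.

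Given a Lagrangian subspace $W\subset V$, choose linear Darboux coordinates $(b,\eta)$ with $W=\{b=0\}$. Then $V=T^*B$ with $B=\mathbb C^N$, and $A\otimes A^{\rm op}=D(B)$. Choose $S\in\mathbb C[x]$ with
$$dS=-\eta\,db|_\Gamma .$$

In this section $|f|=2^{\deg f}$ is the non-archimedean absolute value on $\mathbb C(x)$, extended to an algebraic closure. Vectors carry the maximum norm.

**Lemma 4.** *One can choose $W$ so that $\Gamma\to B$ is finite and $|\sigma(S)-S|\ge4$ for every $\mathbb C(b)$-embedding $\sigma:\mathbb C(x)\to\overline{\mathbb C(x)}$ other than the inclusion.*

*Proof.* Both $\mathbb P(W)$ and the locus at infinity of $\Gamma$ have dimension $N-1$ in $\mathbb P^{2N-1}$. The symplectic group acts transitively on this projective space. So they are disjoint for general $W$, and then $\Gamma\to B$ is finite.

Consider the generic tangent space $T\subset V\otimes\mathbb C(x)$ of $\Gamma$. Its unit ball reduces to a Lagrangian subspace over the residue field. The complex points of the Lagrangian Grassmannian remain Zariski dense after extension of scalars, so we may also take $W$ transverse to this reduction. Then $db$ is an isometry on $T$, and hence $|\partial x_i/\partial b_j|\le1$.

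Every algebraic function $f$ has a Puiseux expansion in $1/x_1$, with coefficients algebraic over $\mathbb C(x_2/x_1,\dots,x_N/x_1)$. It follows that
$$|\partial f/\partial x_i|\le |f|/2,\qquad\text{and so}\qquad|\partial f/\partial b_j|\le|f|/2.\tag{2}$$

We claim that $|\sigma(x)-x|\ge2$. Suppose instead that $\delta=\sigma(x)-x$ has $|\delta|<2$. Let $F$ be a finite extension of the completion of $\mathbb C(x)$ containing the entries of $\delta$. By (2), the Taylor series
$$\tau(f)=\sum_\alpha\frac{\partial_x^\alpha f}{\alpha!}\,\delta^\alpha$$
defines a continuous endomorphism of $F$ that extends $\sigma$, with $\|\tau-1\|<1$. It fixes the completion of $\mathbb C(b)$, over which $F$ is finite. So $\tau^m=1$ for some $m\geq1$. The operator $1+\tau+\dots+\tau^{m-1}$ differs from the scalar $m$ by an operator of norm less than $1$, so it is invertible. Thus $\tau=1$, a contradiction.

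The derivations $\partial/\partial b_j$ commute with $\sigma$, and $\partial S/\partial b=-\eta$. Also $x$ is a linear function of $(b,\eta)$. By (2),
$$2\le|\sigma(x)-x|\le|\sigma(\eta)-\eta|\le|\sigma(S)-S|/2.\qquad∎$$

Fix such a $W$, and let $d$ be the degree of $\Gamma\to B$. Put $E=B\times\mathbb C$, with coordinates $(b,s)$ and dual coordinates $(\xi,\lambda)$. Define
$$\Lambda=\{(b,s;\xi,\lambda):\ \lambda\ne0,\ (b,\xi/\lambda)\in\Gamma,\ s=S(b,\xi/\lambda)\}\subset T^*E .$$
This is a smooth connected conic Lagrangian. Its union with the zero section is closed, since $\Gamma\to B$ is finite. Let $Q(b,s)\in\mathbb C[b,s]$ be the characteristic polynomial of $S$ over $\mathbb C(b)$. The closure of $\Lambda$ is the conormal variety of the hypersurface $Z=\{Q=0\}$. By Lemma 4,
$$Q(b(x),S(x)+u)=u\,Q_1(x,u),\quad\text{and every root $u$ of $Q_1$ has }|u|\ge4.\tag{3}$$
This is a condition on the degrees of the coefficients of $Q_1$, so it holds for almost all $k$.

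We will use (3) in the following geometric form. Consider the map
$$g(x,u)=(b(x),S(x)+u)\in E,$$
and the coordinates $t=1/x_1$, $w_i=x_i/x_1$ for $i\ge2$, and $v=u/x_1$. By (3), the function $Q_1(x,x_1v)/Q_1(x,0)$ is a unit at the generic point of $\{t=v=0\}$. So this point has an affine neighbourhood $Y\subset\operatorname{Spec}\mathbb C[t,w,v]$ such that
$$g\text{ is étale on }Y\setminus\{t=0\},\quad\text{and there }g^{-1}(Z)=\{v=0\}.\tag{4}$$

## 4. A regular holonomic module along $\Lambda$

**Proposition 5.** *There is a regular holonomic $D(E)$-module $\mathcal N$ whose characteristic variety lies in the union of $\Lambda$ and the zero section, with multiplicity one along $\Lambda$.*

In this section norms are Euclidean and "sheaf" means a complex of sheaves of complex vector spaces. We identify $(\xi,\lambda)$ with the real covector $\operatorname{Re}(\xi\,db+\lambda\,ds)$. Write $SS^\times$ for the microsupport with the zero section removed. A sheaf is *simple* along a smooth Lagrangian if its microlocal stalks there have total dimension one [KS, §7.5].

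*Proof.* Fix $\rho>0$, to be chosen in Step 4. Take $c\ge\rho$ bounding $|\eta|$ and $|S|$ on $\Gamma\cap\{|b|\le\rho+1\}$. Put
$$\Omega=\{|\xi|\le3c|\lambda|\}\subset E^*,\qquad U=\{z\in E:|z|<\rho\}.$$

**Step 1. Quantizing a compact part of $\Gamma$.** There is a polynomial symplectomorphism $\Theta$ of $V$ taking $\{\eta=0\}$ to $\Gamma$, namely a linear map followed by $\varphi\times\mathrm{id}$. This is where the invertibility of $\varphi$ is essential.

There is a smooth path $\Theta_t$ of polynomial symplectomorphisms from the identity to $\Theta$. Indeed, the affine symplectic group is connected, and $t^{-1}(\Theta(tz)-\Theta(0))$ joins $\Theta-\Theta(0)$ to its linear part. Let $H_t$ be polynomial Hamiltonians generating this path.

On $\{\lambda\ne0\}\subset T^*E$, the Hamiltonian $\operatorname{Re}(\lambda H_t(b,\xi/\lambda))$ has a complete homogeneous flow. This flow fixes $\lambda$, acts on $(b,\eta)=(b,\xi/\lambda)$ by $\Theta_t$, and changes $s$ by a function of $(b,\eta)$. After a constant is added to $H_t$, its time-one map takes $\Lambda_0=SS^\times(\mathbb C_{\{s=0\}})$ to $\Lambda$.

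Let $P=\{|b|\le\rho+1,\ |\eta|\le3c\}$. Choose a real $\chi\in C_c^\infty(V)$ equal to $1$ near $\bigcup_t\Theta_t\Theta^{-1}(P)$. The function
$$\chi(b,\xi/\lambda)\,\operatorname{Re}(\lambda H_t(b,\xi/\lambda))$$
extends by zero to a smooth homogeneous Hamiltonian on the complement of the zero section. Its flow $\psi_t$ is complete, because $\lambda$ is constant, $(b,\eta)$ moves only within a compact set, and $s$ has bounded speed. The two flows agree on trajectories that end over $P$.

By Guillermou–Kashiwara–Schapira [GKS, Theorem 3.7 and Proposition 3.12], a homogeneous Hamiltonian isotopy acts on locally bounded sheaves by equivalences and moves $SS^\times$ accordingly. Simplicity is preserved, since microlocal type is constant along the Lagrangian swept out by the isotopy [KS, §7.5]. Applying this to $\mathbb C_{\{s=0\}}$ gives a simple sheaf $F$ with $SS^\times(F)=\psi_1(\Lambda_0)$. In particular,
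$$SS^\times(F)\cap(E\times\Omega)=\Lambda\quad\text{over }\{|b|\le\rho+1\}.\tag{5}$$
At these points $|s|\le c$, and the covector lies in the interior of $\Omega$. We must now remove the part of the microsupport outside $\Omega$.

**Step 2. A cut-off kernel.** Let $\Delta=\{|s|>3c|b|\}\subset E$. We claim:

* $SS(\mathbb C_\Delta)\subset E\times\Omega$.
* There is a morphism $\mathbb C_{\{0\}}[-2N-1]\to\mathbb C_\Delta$ whose cone has microsupport disjoint from $E\times\operatorname{int}\Omega$.

For a conic sheaf, the projection of its microsupport to $E^*$ is the support of its Fourier–Sato transform, up to a sign that is irrelevant here [KS, Theorem 5.5.5]. The stalk of the transform of $\mathbb C_\Delta$ at $\zeta=(\xi,\lambda)$ is $R\Gamma_c(\Delta\cap\{\langle\cdot,\zeta\rangle\le0\})$.

Project this set to $s\in\mathbb C^*$. A fibre is an open $2N$-ball intersected with a closed half-space. It has no compactly supported cohomology unless it is the whole ball. Hence the stalk is
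$$R\Gamma(J_\zeta)[-2N-1],\qquad J_\zeta=\{e\in S^1:\operatorname{Re}(\lambda e)\le-|\xi|/3c\}.$$
The set $J_\zeta$ is empty outside $\Omega$, which proves the first claim. It is a closed arc or a point for $\zeta\in\Omega\setminus0$, and it is $S^1$ for $\zeta=0$. The class $1\in H^0(S^1)$ gives a morphism from $\mathbb C_{E^*}[-2N-1]$ to the transform, which is an isomorphism over $\operatorname{int}\Omega$. Its inverse transform proves the second claim.

**Step 3. The cut-off.** Put $F'=F\otimes\mathbb C_{\{|s|\le2c\}}$. For a sheaf $L$ supported in $\overline\Delta$, define a sheaf $L\star F'$ on $U$ as the direct image, under $(z,z')\mapsto z$, of the tensor product of the pullbacks of $L$ by $z'-z$ and of $F'$ by $z'$.

Write $z=(b,s)$ and $z'=(b',s')$. On the support we have $|b'-b|\le|s'-s|/3c\le1$. So the direct image is proper and involves only points with $|b'|<\rho+1$. By [KS, Propositions 5.4.1 and 5.4.4], if $(z;\zeta)\in SS(L\star F')$, then there is such a $z'$ with
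$$(z';\zeta)\in SS(F'),\qquad(z'-z;-\zeta)\in SS(L).\tag{6}$$

Let $G=\mathbb C_\Delta\star F'$ and $(z;\zeta)\in SS^\times(G)$. By Step 2, $\zeta\in\Omega$. Identify real covectors with vectors by the Euclidean metric. Away from the vertex, $SS^\times(\mathbb C_\Delta)$ consists of the outward conormals of $\Delta$. So if $z'\ne z$, then
$$\zeta=\mu\Big(-3c\,\frac{b'-b}{|b'-b|},\ \frac{s'-s}{|s'-s|}\Big)\in\partial\Omega\quad\text{for some }\mu>0.\tag{7}$$

Suppose $|s'|=2c$. Then $z'\ne z$. By (5), the hypersurface $\{|s'|=2c\}$ is non-characteristic for $F$ near $z'$. So [KS, Proposition 5.4.14] gives $\mu'\ge0$ with $(z';\zeta+\mu'(0,s'))\in SS(F)$. The vectors $s'-s$ and $s'$ make an acute angle. By (7), the covector $\zeta+\mu'(0,s')$ therefore lies in $\Omega\setminus0$. This contradicts (5), since $|s'|>c$.

Hence $|s'|<2c$. Now (5) shows that $(z';\zeta)\in\Lambda$ and $\zeta\in\operatorname{int}\Omega$. By (7), $z'=z$. We have proved that $SS^\times(G)\subset\Lambda$.

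Next apply (6) with $L$ the cone from Step 2. It shows that $F[-2N-1]|_U\to G$ is a microlocal isomorphism on $U\times\operatorname{int}\Omega$. So $G$ is simple along $\Lambda|_U$.

**Step 4. Extension to $E$.** Choose a finite algebraic $\mu$-stratification of $E$, in particular a Whitney stratification, with connected strata whose conormal bundles cover $\Lambda$. Take $\rho_0$ so large that every stratum meets $\{|z|<\rho_0\}$ and all spheres of radius at least $\rho_0$ are transverse to the strata. Use $\rho=\rho_0+1$ above.

The sheaf $G$ is weakly constructible for this stratification [KS, Proposition 8.4.1]. Thom's isotopy lemma gives a stratum-preserving homeomorphism $h:E\to U$ that is the identity on $\{|z|<\rho_0\}$. Then $G_1=h^{-1}G$ is weakly constructible on $E$.

By [KS, Theorem 8.5.5], $SS(G_1)$ is a union of closures of conormal bundles of strata. Each of these is irreducible and has a nonempty open part over $\{|z|<\rho_0\}$, where $G_1=G$. Hence $SS^\times(G_1)=\Lambda$. Since $\Lambda$ is connected, $G_1$ is simple along it.

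**Step 5. Finite-dimensional stalks.** Let $G_2$ be the cone of the natural map from the constant sheaf with value $R\Gamma(E;G_1)$ to $G_1$. It is again simple, with $SS^\times(G_2)=\Lambda$.

Fix $z\in E$. For small $\varepsilon$ and $a$ sufficiently close to $z$, the stalk $(G_1)_z$ is computed on the ball $B_\varepsilon(a)$. By Sard's theorem we can choose $a$ so that the graph of $d|\cdot-a|^2$ meets $\Lambda$ transversally. The intersection is discrete and semialgebraic, hence finite. This graph meets the zero section only at $a$.

By the microlocal Morse lemma [KS, §5.4], the cone of $R\Gamma(E;G_1)\to R\Gamma(B_\varepsilon(a);G_1)$ is a finite iterated extension of microlocal stalks along $\Lambda$. So $(G_2)_z$ is finite-dimensional, and $G_2$ is algebraically constructible.

By the Riemann–Hilbert correspondence [HTT, Chapter 7], $G_2$ is the de Rham complex of a bounded complex with regular holonomic algebraic cohomology modules. Their characteristic varieties lie in $SS(G_2)$. The microlocal stalk along $\Lambda$ is exact for the perverse $t$-structure, up to shift [KS, §10.3]. So their multiplicities along $\Lambda$ add up to one, and one of them is the required $\mathcal N$. ∎

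## 5. The support modulo $p$

Put $\widetilde{\mathcal N}=\mathcal N[\partial_s^{-1}]$. This is a $D$-module on $B\times\mathbb G_m$, with $\partial_s$ as the coordinate on $\mathbb G_m$. Define the $D(B)$-module
$$M=\widetilde{\mathcal N}/(\partial_s-1)\widetilde{\mathcal N}.$$

**Proposition 6.** *The module $M$ is a vector bundle of rank $d$ on $B$, and $\operatorname{Supp}M_k\subset\Gamma$ for almost all $k$.*

*Proof.* Complete $T^*E$ fibrewise to a projective bundle. The chart $\lambda\ne0$ is an affine space with coordinates
$$b,\quad s,\quad\eta=\xi/\lambda,\quad\hbar=1/\lambda.$$
Let $\Sigma$ be the part of the closure of $\operatorname{Supp}\mathcal N_k$ in this chart, with its reduced structure. We regard $x$ and $y$ as linear functions of $(b,\eta)$, and embed $\Gamma$ in $\{\hbar=0\}$ by $s=S$. We will show that $y=\varphi(x)$ on $\Sigma$.

**Step 1. $\Sigma$ is finite over $\operatorname{Spec}k[b,\hbar]$.** Reduce a good order filtration $F_\bullet$ of $\mathcal N$ modulo $p$. The module $\bigoplus_jF_{pj}\mathcal N_k$ is finitely generated over the Rees ring of the centre. It defines a coherent extension $\mathcal G$ of $\mathcal N_k$ to the projective bundle, with no sections supported at infinity.

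The restriction of $\mathcal G$ to infinity has a filtration with $p$ subquotients, coming from $\operatorname{gr}\mathcal N_k$ in the $p$ residue classes of degrees. By Proposition 5, each is supported on $\Gamma$. Each has generic length one over the symbols, hence length $p^N$ over their $p$-th powers. Therefore
$$\mathcal G|_\infty\text{ has support }\Gamma\text{ and generic length }p^{N+1}.\tag{8}$$

We apply the valuative criterion at a generic point of $\Sigma$. Take a valuation with $|b|\le1$ and $|\hbar|\le1$, so that $|\lambda|\ge1$.

Use Lemma 3 with $t=1/s$, $v=1$ and $\vartheta=s\partial_s$, on the affine variety $\{t^dQ(b,1/t)\ne0\}$. This variety contains all of $\{t=0\}$. If $|s|>1$, the lemma gives $|s\lambda|\le1$, which is impossible. So $|s|\le1$.

If $|\xi|>|\lambda|$, the point would specialize to a point at infinity with $\lambda=0$, contrary to (8). So $|\eta|\le1$. This proves finiteness.

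By (8) and the absence of $\hbar$-torsion, $\mathcal G$ has generic rank $dp^{N+1}$ over $\iota(k[b,\hbar])$. By Lemma 1, $\widetilde{\mathcal N}$ is $\mathcal O$-coherent on $B\times\mathbb G_m$. It is therefore a vector bundle, and so are almost all its reductions. Its rank is $d$, which proves the first assertion.

**Step 2. $\Sigma$ is a deformation of $\Gamma$.** Since $\widetilde{\mathcal N}_k$ is a vector bundle, every component of $\Sigma$ surjects onto $\operatorname{Spec}k[b,\hbar]$. Each component thus contains $\Gamma$, and has degree at least $d$. The generic length of $\mathcal G$ along it is at least $p^{N+1}$. By the rank computed above, $\Sigma$ is irreducible of degree exactly $d$. In particular, its fibre at $\hbar=0$ is generically reduced.

Let $C$ be the normalization of $\mathcal O(\Sigma)$. The ring $C/\hbar C$ has no embedded primes and has generic degree $d$ over $k[b]$. It is therefore a domain, finite and birational over $\mathcal O(\Gamma)=k[x]$. So $C/\hbar C=k[x]$.

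Suppose that $y\ne\varphi(x)$ on $\Sigma$. Then there are $m\ge1$ and a nonzero vector $\psi\in k[x]^N$ with
$$y\equiv\varphi(x)+\hbar^m\psi(x)\pmod{\hbar^{m+1}C}.\tag{9}$$
We will contradict this by an estimate at infinity.

**Step 3. The estimate.** Let $\mathbb K$ be a complete algebraically closed extension of $k(x)$, with $|f|=2^{\deg f}$ on $k(x)$. Let $x^0\in\mathbb K^N$ be the tautological point, and let $b^0,\eta^0,S^0$ be the values of $b,\eta,S$ at $\gamma(x^0)$.

The fibre $\Sigma^0$ of $\Sigma$ over $b^0$ is finite and flat of degree $d$ over $\mathbb K[\hbar]$. On it, consider the functions
$$u=s-S^0,\qquad a_i=\sum_j(\eta_j-\eta_j^0)\,\frac{\partial b_j}{\partial x_i}(x^0).$$
We claim that at every $\mathbb K$-point of $\Sigma^0$,
$$|\hbar|\le1\ \text{ and }\ |u|<2\quad\Longrightarrow\quad|u|\le1\ \text{ and }\ |a_i|\le\tfrac12.\tag{10}$$

The fibre at $\hbar=0$ is the fibre of $\Gamma$ over $b^0$. By (3), it has exactly one point with $|u|<2$, counted with multiplicity. This point is $\gamma(x^0)$, where $u=a_i=0$.

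A point with $\hbar\ne0$ is a covector in $\operatorname{Supp}\mathcal N_k$ at $g(x^0,u)$. Its pullback by $g$ lies in $\operatorname{Supp}g^*\mathcal N_k$, and equals
$$\lambda(\eta\,db+dS+du)=\lambda\Big(\sum_i a_i\,dx_i+du\Big).$$
By (4), Lemma 3 applies to $g^*\mathcal N$ on $Y$. The following vector fields, written on the left in the coordinates $(x,u)$, are logarithmic:
$$u\partial_u=v\partial_v,\qquad x_1\partial_{x_i}=\partial_{w_i}\ \ (i\ge2),\qquad x_1\partial_{x_1}=-t\partial_t-v\partial_v-\sum_i w_i\partial_{w_i}.$$
If $|u|<2$, then $|t|<1$, $|v|<1$, and the residues of the $w_i$ are algebraically independent. So $(x^0,u)$ specializes to the generic point of $\{t=v=0\}$, and every function in $\mathcal O(Y_k)$ has absolute value at most $1$ there. Lemma 3 gives $|\lambda u|\le1$ and $|\lambda x_1^0a_i|\le1$. Since $|\lambda|\ge1$, this proves (10).

By (10), the affinoid $\Sigma^0\cap\{|\hbar|\le1\}$ is the disjoint union of its affinoid subdomains $\{|u|\le1\}$ and $\{|u|\ge2\}$. Each is therefore finite and flat over the closed unit disc. The first has degree one, as we see at $\hbar=0$, so it is isomorphic to the disc. On it, $a_i=\sum_l a_{il}\hbar^l$ is a convergent power series with supremum norm at most $\frac12$. Hence
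$$|a_{il}|\le\tfrac12\quad\text{for all }i,l.\tag{11}$$

**Step 4. Conclusion.** Along this branch $b=b^0$ is constant and (9) holds. Since $\Gamma\to B$ is étale at $x^0$, we get $x=x^0+\hbar^m\delta+O(\hbar^{m+1})$ for some $\delta\in\mathbb K^N$. The corresponding point of $V$ is
$$\gamma(x^0)+\hbar^m\nu+O(\hbar^{m+1}),\qquad\nu=d\gamma(\delta)+(\psi(x^0),0).$$
The $b$-component of $\nu$ vanishes, and $\Gamma$ is Lagrangian. Therefore
$$a_{im}=\pm\,\omega_V(\nu,\partial_{x_i}\gamma)=\pm\,\omega(\psi,\partial_{x_i}\varphi)(x^0).$$
The right side is a polynomial, and by (11) it has negative degree. So it vanishes for every $i$. As $d\varphi$ is invertible, $\psi=0$, a contradiction.

Thus $y=\varphi(x)$ on $\Sigma$. On $M_k$ we have $\iota(\lambda)=\partial_s^p=1$, so $\iota(\xi)=\iota(\eta)$. Hence $\operatorname{Supp}M_k\subset\Gamma$. ∎

## 6. Proofs of the theorem and corollaries

**Existence.** View $M$ as an $A$-bimodule. For almost all $k$, the module $M_k$ is projective of rank $dp^N$ over $\iota(k[b])$. So it is Cohen–Macaulay of dimension $N$, with generic length $p^N$ along $\Gamma$.

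The Azumaya algebra $A_k\otimes A_k^{\rm op}$ has degree $p^N$, so the generic stalk of $M_k$ is simple. The ideal of $\Gamma$ therefore kills this stalk, and hence kills $M_k$. Thus $M_k$ is a vector bundle of rank $p^N$ on the smooth variety $\Gamma$, and (1) holds. The map
$$(A_k\otimes A_k^{\rm op})|_\Gamma\to\operatorname{End}_{\mathcal O(\Gamma)}(M_k)$$
is a homomorphism of Azumaya algebras of equal degree, hence an isomorphism. So $M_k$ is an invertible bimodule.

By Lemma 1, $M$ is finitely generated on each side. Regard it as a left module. The right modules $\operatorname{Ext}^i_A(M,A)$ are finitely generated, and their formation commutes with reduction for almost all $k$. So they vanish for $i>0$. As $A$ has finite global dimension, $M$ is projective.

The right action gives a map from $A$ to $\operatorname{End}_A(M)=M^*\otimes_AM$. Its cokernel is a finitely generated right $A$-module with zero reductions, so it is zero. Since $A$ is simple, this map is injective and $M$ is a generator. By Morita theory, $K_\varphi:=M$ is invertible.

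**Uniqueness and the group law.** If $K$ and $K'$ both quantize $\varphi$, apply Lemma 2 to $K'\otimes_AK^{-1}$. By (1), $K_\varphi\otimes_AK_{\varphi'}$ quantizes $\varphi\circ\varphi'$, so our map is a homomorphism. If $K_\varphi\cong A$, then $\varphi$ is the identity for almost all $k$, so $\varphi=\mathrm{id}$.

**Surjectivity.** Let $L$ be invertible, with an invertible model over a ring $R$ smooth over $\mathbb Z$. Each $L_k$ induces an automorphism of the centre. So there is a polynomial automorphism $\varphi_k$ over $k$ satisfying (1) for $L_k$.

*The degrees of the $\varphi_k$ are bounded.* Fix $0\ne m\in L$. Since $L$ has rank one, there are $a_i,c_i\in A$, with $c_i\ne0$, such that $\hat x_imc_i=ma_i$. For almost all $k$ this gives
$$\iota(x_i\circ\varphi_k)=(a_ic_i^{-1})^p$$
in the skew field of $A_k$. Hence $\deg(x_i\circ\varphi_k)\le\deg a_i$. The same argument for $L^{-1}$ bounds the degrees of the inverses.

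*Each $\varphi_k$ is symplectic.* Lift $R\to k$ to the Witt ring $W_2(k)$. For central $a,b\in A_k$, the bracket $[\tilde a,\tilde b]/p$ of lifts corresponds under $\iota$ to the standard Poisson bracket, up to sign [BK]. Suppose $am=ma'$ and $bm=mb'$ for all $m\in L_k$. On $L_{W_2(k)}$, the operators $m\mapsto\tilde am-m\tilde a'$ and $m\mapsto\tilde bm-m\tilde b'$ take values in $pL_{W_2(k)}$, so both of their composites vanish. Their commutator is
$$m\mapsto[\tilde a,\tilde b]\,m-m\,[\tilde a',\tilde b'].$$
By flatness, $\varphi_k$ preserves the bracket.

The $\varphi_k$ are thus closed points of one affine $R$-scheme of finite type, which parametrizes symplectomorphisms that have bounded degree together with their inverses. Some irreducible component $\operatorname{Spec}R'$ of the closure of this set dominates $\operatorname{Spec}R$. Embed the domain $R'$ in $\mathbb C$ over $R$.

The universal point gives $\varphi\in\operatorname{Symp}_n$ which reduces to $\varphi_k$ at a dense set of closed points of $\operatorname{Spec}R'$. Lemma 2, applied to $L\otimes_AK_\varphi^{-1}$, gives $L\cong K_\varphi$. The theorem is proved. ∎

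**Proof of Corollary A.** We have $\operatorname{Pic}(\operatorname{Mat}_rA)=\operatorname{Pic}(A)$. The outer automorphism group is the subgroup of those $K$ for which $K^{\oplus r}\cong A^{\oplus r}$ as left modules. By Stafford [St1], finitely generated projective $A$-modules of rank at least two are free. So this subgroup is the whole group. ∎

**Proof of Corollary B.** Apply the theorem to the bimodule $A$ with left action twisted by $\Phi$. Injectivity holds because the units of $A$ are scalars.

If $\Phi$ is defined over $R$, uniqueness shows that $\varphi$ is fixed by $\operatorname{Aut}(\mathbb C/R)$. So each coefficient of $\varphi$ has the form $a/q$ with $a,q\in R$. For large $p$, its $p$-th power modulo $p$ is a coefficient of the automorphism of the centre of $A_n(R/p)$, and so lies in $R/p$. This ring is normal, so $a\in(q,p)$ for all large $p$. Generic freeness of $R/q$ over $\mathbb Z$ now gives $a/q\in R\otimes\mathbb Q$. ∎

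**Proof of Corollary C.** The equivalence $K_\varphi\otimes_A-$ preserves holonomicity and multiplicities, and moves supports by $\varphi$. So we may assume that $L$ is the zero section. Then $\mathcal O(\mathbb C^n)$ is a solution. By Lemma 1, any solution is a line bundle with connection $d+df$. Its support is the graph of $df$, so $df=0$. The Lagrangians of [KF] have no such module, which gives the last assertion. ∎
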